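\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\title{Holomorphic distributions on compact ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\maketitle

\begin{abstract}
Koziarz and Mok proved that a compact quotient of the complex ball has no holomorphic submersion onto a ball quotient of smaller positive dimension. The kernel of such a submersion would be a subbundle of the tangent bundle, and one may ask whether the tangent bundle has any proper non-zero holomorphic subbundle, integrable or not. Projective spaces of odd dimension at least three do have one. In this paper, we prove that compact ball quotients have none, in any dimension and of any rank. We deduce this from a description of the compact complex manifolds which are transverse to the contact structure on the projectivized cotangent bundle of a ball quotient.

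\vspace{0.5cm}

\noindent\textbf{Keywords}: Ball quotient, holomorphic distribution, contact structure, Bott vanishing, totally geodesic submanifold \\ \textbf{Classification}: 32Q30 (Primary), 32M25, 53C55 (Secondary)
\end{abstract}

\section{Introduction}

A regular holomorphic distribution on a complex manifold $X$ of dimension $n$ is a holomorphic subbundle $\cD \subset T_X$ of rank $r$, with $0<r<n$. If $\cD$ is stable under the Lie bracket, it is a regular foliation. A projective manifold has many saturated subsheaves of $T_X$ of each rank, but they usually fail to be subbundles along a non-empty closed set. The existence of a regular distribution is therefore a global condition on $X$.

For instance, the kernel of the differential of a submersion is a regular foliation. For a non-integrable example, fix a symplectic form on $\C^{n+1}$, with $n \geq 3$ odd, and attach to each point of $\PP^n$ its orthogonal hyperplane. This gives the contact distribution on $\PP^n$.

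We are interested in the manifolds which are dual to $\PP^n$. By a ball quotient we mean a manifold $X=\B^n/\Gamma$, where $\B^n \subset \C^n$ is the unit ball and $\Gamma \subset {\rm PU}(n,1)$ is discrete and torsion free. Several kinds of distributions are known not to exist when $X$ is compact. Since $T_X$ is stable, it has no proper direct summand, and by a theorem of Demailly (\cite{demailly}) there is no contact structure on $X$. If $n=2$, every distribution is a foliation, and so belongs to the theory of regular foliations on surfaces developed by Brunella (\cite{brunella}). In this dimension Liu and Kapovich showed that $X$ has no submersion onto a curve (\cite{liu}, \cite{kapovich}). In arbitrary dimension, Koziarz and Mok proved the following:

\begin{thm}[\cite{koziarzmok}]\label{thm:km}
Let $\Gamma \subset {\rm PU}(n,1)$ be a cocompact lattice and let $0<m<n$. Then no holomorphic submersion $\B^n \rightarrow \B^m$ is equivariant with respect to a homomorphism $\Gamma \rightarrow {\rm PU}(m,1)$.
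\end{thm}

There is also a rigidity theorem for distributions which are given only along a submanifold (see also \cite{jahnke}):

\begin{thm}[\cite{mok}]\label{thm:mok}
Let $f\colon Y \rightarrow X$ be a holomorphic immersion of a compact complex manifold in a ball quotient. If $T_Y$ has a holomorphic complement in $f^*T_X$, then $f$ is totally geodesic.
\end{thm}

These results lead to the following question:

\begin{ques}\label{ques}
Does some compact ball quotient carry a regular holomorphic distribution?
\end{ques}

As far as we know, this question has been open for $n \geq 3$. The usual obstruction to regular foliations is Bott's vanishing theorem (\cite{bott}), and it requires integrability. Counting zeros of twisted $1$-forms is not enough either: for $n$ odd, the top Chern class of $\Omega^1_X \otimes K_X^{-2/(n+1)}$ vanishes on a compact ball quotient, by Hirzebruch proportionality, because it vanishes on $\PP^n$. Our main result answers question \ref{ques} in all dimensions and ranks:

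\begin{thm}\label{thm:main}
Let $X$ be a compact ball quotient. Then the only holomorphic subbundles of $T_X$ are $0$ and $T_X$.
\end{thm}

We obtain it from a statement in contact geometry. Let $\cP_X$ be the bundle of hyperplanes of $T_X$, with its canonical contact form $\theta$. We say that a holomorphic map $g\colon P \rightarrow \cP_X$ is \emph{transverse} if $g^*\theta$ vanishes at no point of $P$. If $Y \rightarrow X$ is a totally geodesic immersion of a ball quotient of positive dimension, then a hyperplane of $T_Y$ and the normal space of $Y$ span a hyperplane of $T_X$, and this defines a transverse map $\cP_Y \rightarrow \cP_X$. These maps account for all compact transverse images:

\begin{thm}\label{thm:contact}
Let $X$ be a ball quotient, not necessarily compact. Let $P$ be a compact connected complex manifold and let $g\colon P \rightarrow \cP_X$ be a transverse holomorphic map. Then there are a compact ball quotient $Y$ and a totally geodesic holomorphic immersion $Y \rightarrow X$ such that $g(P)$ is the image of $\cP_Y$.
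\end{thm}

This theorem has two further consequences. The first is that theorem \ref{thm:main} remains true when linear subspaces are replaced by arbitrary smooth projective varieties, whose isomorphism class may vary from point to point.

\begin{cor}\label{cor:cones}
Let $X$ be a compact ball quotient, and let $M \rightarrow X$ be the bundle of lines or the bundle of hyperplanes of $T_X$. If $Z \subset M$ is a compact connected complex submanifold and $Z \rightarrow X$ is a submersion, then $Z=M$.
\end{cor}

The second is that in theorem \ref{thm:mok} it suffices to have a proper subbundle which is transverse to $Y$, for instance a field of hyperplanes.

\begin{cor}\label{cor:split}
Let $f\colon Y \rightarrow X$ be a holomorphic immersion of a compact connected complex manifold in a ball quotient. Let $\cD \subsetneq f^*T_X$ be a holomorphic subbundle such that $\cD + T_Y = f^*T_X$ at every point. Then $f$ is totally geodesic and the sum is direct.
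\end{cor}

The proof of theorem \ref{thm:contact} uses a closed semipositive $(1,1)$-form $\alpha$ on $\cP_X$, whose kernel has rank one and is tangent to the lifts of complex geodesics. We first show that the top power of $\alpha$ has integral zero on the image $Z$ of a transverse map. As in Bott's theorem, the reason is the existence of a connection with degenerate curvature. Here the connection comes from the projective structure of $X$, through a form of the projective invariance of the Killing operator (see \cite{eastwood}), and so no integrability is needed.

By semipositivity, $Z$ is then tangent to the kernel of $\alpha$. This way of passing from a cohomological identity to a pointwise one was used for ball quotients in \cite{caomok} and \cite{koziarzmok}. Finally, the kernel of $\alpha$ is not a holomorphic subbundle, and we show by a local computation that the only complex submanifolds tangent to it are the open subsets of the $\cP_Y$. This last step is an analogue of Gray's theorem that quaternionic submanifolds of a quaternionic K\"ahler manifold are totally geodesic (\cite{gray}).

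\section{Preliminaries}

This section describes $\cP_X$ in homogeneous coordinates and computes the form $\alpha$ in a moving frame. It also recalls the Nash blow-up, which we need because the image of a transverse map may be singular. All our statements are trivial for $n=1$, so we assume $n \geq 2$.

\subsubsection*{The bundle of tangent hyperplanes}

Let $V=\C^{n+1}$, with a Hermitian form $\langle\,,\rangle$ of signature $(n,1)$ which is linear in the first variable. We identify $\B^n$ with the set of negative lines $x \subset V$, so that $T_x\B^n = {\rm Hom}(x,V/x)$. Hyperplanes of $T_x\B^n$ correspond to hyperplanes $H \subset V$ containing $x$. Thus
\[\cP_{\B^n} = \{(x,H) \mid x \in \B^n,\ x \subset H\}\]
is a complex manifold of dimension $2n-1$, and $\cP_X = \cP_{\B^n}/\Gamma$ for $X = \B^n/\Gamma$. We denote the pairing between $V^*$ and $V$ by a dot.

\begin{defi}\label{def:coordinates}
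Let $U \subset \cP_X$ be a small open set. A system of \emph{homogeneous coordinates} on $U$ is a pair of holomorphic maps $z\colon U \rightarrow V\setminus\{0\}$ and $\zeta\colon U \rightarrow V^*\setminus\{0\}$ such that $(\C z,\ker\zeta)$ is a section of $\cP_{\B^n} \rightarrow \cP_X$ over $U$. We have $\zeta\cdot z=0$, and the \emph{contact form} in these coordinates is
\[\theta = \zeta\cdot dz = -\,d\zeta\cdot z.\]
\end{defi}

Locally, any other system of homogeneous coordinates is obtained by the following two operations:
\begin{equation}\label{eq:changes}
(z,\zeta) \mapsto (\gamma z,\zeta\circ\gamma^{-1}), \qquad (z,\zeta) \mapsto (fz,k\zeta),
\end{equation}
where $\gamma \in {\rm U}(V)$ is constant and $f,k$ are holomorphic functions without zeros. The first preserves $\theta$ and the second multiplies it by $fk$.

\begin{rmk}\label{rmk:transverse}
A tangent vector to $\cP_X$ at a hyperplane $h \subset T_xX$ is annihilated by $\theta$ if, and only if, its projection to $T_xX$ lies in $h$. Hence a map $g\colon P \rightarrow \cP_X$ lying over $f\colon P \rightarrow X$ is transverse if, and only if, $df(T_pP) \not\subset g(p)$ for all $p \in P$. This is always the case when $f$ is a submersion.
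\end{rmk}

\begin{rmk}\label{rmk:geodesic}
Let $V_0 \subset V$ be a subspace of signature $(m,1)$, with $m \geq 1$. The negative lines of $V_0$ form a totally geodesic ball $\B_0 \subset \B^n$ of dimension $m$. The map $\cP_{\B_0} \rightarrow \cP_{\B^n}$ of the introduction identifies $\cP_{\B_0}$ with
\[\{(x,H) \in \cP_{\B^n} \mid x \subset V_0,\ H \supset V_0^\perp\},\]
which is a closed connected complex submanifold of dimension $2m-1$. The restriction of $\theta$ to it is the contact form of $\cP_{\B_0}$, so this map is transverse.
\end{rmk}

\subsubsection*{A semipositive form}

Let $(z,\zeta)$ be homogeneous coordinates and write $\zeta = \langle\,\cdot\,,y\rangle$. The map $y$ is antiholomorphic. It is orthogonal to the negative vector $z$, so $\langle y,y\rangle>0$. Put
\[N_0 = \sqrt{-\langle z,z\rangle},\qquad N_1 = \sqrt{\langle y,y\rangle},\qquad \varphi = \log N_1^2-\log N_0^2.\]
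The first operation in (\ref{eq:changes}) preserves $\varphi$, and the second adds $\log|k/f|^2$ to it. Therefore
\[\alpha = i\partial\dbar\varphi\]
is a globally defined closed real $(1,1)$-form on $\cP_X$.

To compute it, let $e_0=z/N_0$ and $e_1=y/N_1$. Let $E$ be the orthogonal complement of $e_0$ and $e_1$. It is a smooth subbundle of rank $n-1$ of the trivial bundle with fiber $V$, and $\langle\,,\rangle$ is positive definite on it. Let $\nabla^0$ be the connection on $E$ given by $d$ followed by orthogonal projection. Differentiating the inner products of $e_0$, $e_1$ and a section $e$ of $E$, we find
\begin{equation}\label{eq:frame}
\begin{aligned}
de_0 &= i\rho_0\, e_0+\tau\, e_1+a,\\
de_1 &= \bar\tau\, e_0+i\rho_1\, e_1+b,\\
de &= \langle e,a\rangle\, e_0-\langle e,b\rangle\, e_1+\nabla^0e.
\end{aligned}
\end{equation}
Here $\rho_0,\rho_1$ are real $1$-forms, $\tau$ is a complex $1$-form, and $a,b$ are $1$-forms with values in $E$. We write $a_j,b_j$ for the components of $a,b$ in a local unitary frame $e_2,\dots,e_n$ of $E$.

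\begin{lem}\label{lem:alpha}
The forms $\tau$, $a_j$, $\bar b_j$ are a basis of the $(1,0)$-forms, and
\[\alpha = -d(\rho_0+\rho_1) = i\sum_{j=2}^n \left(a_j\wedge\bar a_j+\bar b_j\wedge b_j\right).\]
In particular $\alpha$ is semipositive, and its kernel is the smooth complex line bundle $\cK=\{a=b=0\}$.
\end{lem}
\begin{proof}
We have $\tau=\langle dz,e_1\rangle/N_0$, $a_j=\langle dz,e_j\rangle/N_0$ and $b_j=\langle dy,e_j\rangle/N_1$. Since $z$ is holomorphic and $y$ is antiholomorphic, $\tau$, $a_j$ and $\bar b_j$ have type $(1,0)$. By (\ref{eq:frame}), a real tangent vector annihilated by all of them moves neither the line $\C e_0$ nor the line $\C e_1$ to first order, and so it is zero. As there are $2n-1$ forms, they are a basis.

Computing $\langle dz,z\rangle/\langle z,z\rangle$ in two ways gives $\partial\log N_0^2=d\log N_0+i\rho_0$. In the same way, $\dbar\log N_1^2=d\log N_1+i\rho_1$. Hence
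\[d(i\rho_0)=-\partial\dbar\log N_0^2,\qquad d(i\rho_1)=\partial\dbar\log N_1^2,\]
and so $\alpha=-d(\rho_0+\rho_1)$. On the other hand, the $e_0$-component of $d^2e_0=0$ and the $e_1$-component of $d^2e_1=0$ are
\[d(i\rho_0)=\tau\wedge\bar\tau+\sum a_j\wedge\bar a_j,\qquad d(i\rho_1)=-\tau\wedge\bar\tau+\sum\bar b_j\wedge b_j.\]
Adding these and multiplying by $i$, we get the second expression for $\alpha$.
\end{proof}

We will also use the $E$-components of the identities $d^2e_0=d^2e_1=d^2e=0$. They are
\begin{equation}\label{eq:structure}
\nabla^0a=i\rho_0\wedge a+\tau\wedge b,\qquad \nabla^0b=\bar\tau\wedge a+i\rho_1\wedge b,
\end{equation}
and, denoting by $R^0$ the curvature of $\nabla^0$,
\begin{equation}\label{eq:curvature}
R^0e=\langle e,a\rangle\wedge a-\langle e,b\rangle\wedge b.
\end{equation}

\subsubsection*{The Nash blow-up}

Let $Z$ be a compact irreducible analytic subset of dimension $d$ of a complex manifold $M$. The closure of $\{T_qZ \mid q \in Z_{\rm reg}\}$ in the Grassmann bundle of $d$-planes of $T_M$ is a compact irreducible analytic set, bimeromorphic to $Z$, called the Nash blow-up of $Z$ (see \cite{nobile}). It provides a substitute for the tangent bundle of $Z$:

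\begin{lem}\label{lem:nash}
Let $g\colon P \rightarrow M$ be a holomorphic map of complex manifolds, with $P$ compact and connected. Let $Z=g(P)$ and $d=\dim(Z)$. Then there are a compact complex manifold $\hat Z$, a bimeromorphic morphism $\mu\colon \hat Z \rightarrow Z$ and a holomorphic subbundle $\cT \subset \mu^*T_M$ of rank $d$ such that:
\begin{itemize}
\item[(a)] $d\mu(T_{\hat Z}) \subset \cT$;
\item[(b)] for each $q \in \hat Z$ there is $p \in P$ with $g(p)=\mu(q)$ and $dg(T_pP) \subset \cT_q$.
\end{itemize}
\end{lem}
\begin{proof}
By Remmert's proper mapping theorem, $Z$ is an irreducible analytic set. Let $\hat Z$ be a resolution of singularities of its Nash blow-up, and let $\cT$ be the pullback of the tautological bundle. At the points $q$ of the dense open set $\mu^{-1}(Z_{\rm reg})$ we have $\cT_q=T_{\mu(q)}Z$. So (a) holds there, and hence everywhere.

For (b), take points $q_l \in \mu^{-1}(Z_{\rm reg})$ converging to $q$, and points $p_l \in P$ with $g(p_l)=\mu(q_l)$. Then $dg(T_{p_l}P) \subset \cT_{q_l}$. Since $P$ is compact, a subsequence of $(p_l)$ converges, and its limit $p$ has the required property.
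\end{proof}

\section{Proof of main result}

We now prove theorem \ref{thm:contact}, which will follow from corollary \ref{cor:tangent} and proposition \ref{prop:rigidity}, and then deduce the other statements of the introduction from it. We start with the vanishing theorem.

\begin{prop}\label{prop:vanishing}
Let $X$ be a ball quotient, let $\hat Z$ be a compact complex manifold of dimension $d$, and let $\mu\colon\hat Z \rightarrow \cP_X$ be holomorphic. Suppose that $d\mu(T_{\hat Z})$ is contained in a subbundle $\cT \subset \mu^*T_{\cP_X}$ of rank $d$, and that $\theta$ is non-zero on every fiber of $\cT$. Then
\[\int_{\hat Z}\mu^*\alpha^d=0.\]
\end{prop}
\begin{proof}
Choose a smooth complex line subbundle $\Lambda \subset \cT$ complementary to $\cT\cap\ker\theta$. Let $(z,\zeta)$ be homogeneous coordinates on an open set $U \subset \cP_X$. Over $\mu^{-1}(U)$ we regard $dz$, $d\zeta$ and $\theta$ as holomorphic sections of the vector bundle $\mu^*\Omega^1_{\cP_X}$, with values in $V$, $V^*$ and $\C$ respectively. Let $w$ be the smooth section of $\Lambda$ with $\theta(w)=1$, and put
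\[z'=dz(w),\qquad \zeta'=d\zeta(w).\]
These are smooth maps from $\mu^{-1}(U)$ to $V$ and $V^*$, and they satisfy $\zeta\cdot z'=1$ and $\zeta'\cdot z=-1$. We define a smooth section of $\mu^*\Omega^1_{\cP_X}$ over $\mu^{-1}(U)$ by
\[A=d\zeta\cdot z'+\zeta'\cdot dz-(\zeta'\cdot z')\,\theta.\]

Let us see how $A$ depends on the coordinates. The first operation in (\ref{eq:changes}) does not change it. The second replaces $\theta$ by $fk\theta$ and $w$ by $w/(fk)$. Writing $s=df(w)/f$ and $t=dk(w)/k$, it replaces $z'$ by $(z'+sz)/k$ and $\zeta'$ by $(\zeta'+t\zeta)/f$. The three terms in $A$ therefore transform as follows:
\begin{align*}
d\zeta\cdot z' &\mapsto \Big(d\zeta+\frac{dk}{k}\zeta\Big)\cdot(z'+sz)=d\zeta\cdot z'+\frac{dk}{k}-s\theta,\\
\zeta'\cdot dz &\mapsto (\zeta'+t\zeta)\cdot\Big(dz+\frac{df}{f}z\Big)=\zeta'\cdot dz-\frac{df}{f}+t\theta,\\
(\zeta'\cdot z')\,\theta &\mapsto \big((\zeta'+t\zeta)\cdot(z'+sz)\big)\,\theta=(\zeta'\cdot z'+t-s)\,\theta.
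\end{align*}
Thus $A$ is replaced by $A+dk/k-df/f$, which is also the rule followed by $\partial\varphi$. Let $B=A\circ d\mu$, a $(1,0)$-form on $\mu^{-1}(U)$. We have shown that the local forms $B-\mu^*\partial\varphi$ glue to a smooth $(1,0)$-form $C$ on $\hat Z$. Since $\dbar\partial\varphi=i\alpha$, the local forms $\dbar B$ glue to
\[\beta=i\mu^*\alpha+\dbar C.\]

We claim that $\beta^d=0$ at every point. Let $\bar\xi$ be a tangent vector of type $(0,1)$ on $\hat Z$. Since $dz$, $d\zeta$ and $\theta$ are holomorphic sections,
\[\dbar_{\bar\xi}A=d\zeta\cdot\bar\xi(z')+\bar\xi(\zeta')\cdot dz-\bar\xi(\zeta'\cdot z')\,\theta.\]
Evaluating this covector on $w$, we get
\[(\dbar_{\bar\xi}A)(w)=\zeta'\cdot\bar\xi(z')+\bar\xi(\zeta')\cdot z'-\bar\xi(\zeta'\cdot z')=0.\]
As $d\mu$ is holomorphic, $\beta(\bar\xi,\eta)=(\dbar_{\bar\xi}A)(d\mu(\eta))$ for every vector $\eta$ of type $(1,0)$. So $\beta(\bar\xi,\eta)$ depends on $\eta$ only through the class of $d\mu(\eta)$ in $\cT/\Lambda$, which has rank $d-1$. The $d\times d$ matrix of the $(1,1)$-form $\beta$ is then singular, and the claim follows.

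Finally, $\beta^d-(i\mu^*\alpha)^d$ is the $\dbar$ of a form of type $(d,d-1)$, hence it is exact. By Stokes' theorem, $\int_{\hat Z}\mu^*\alpha^d=0$.
\end{proof}

Together with the semipositivity of $\alpha$, this gives a pointwise statement:

\begin{cor}\label{cor:tangent}
Let $g\colon P \rightarrow \cP_X$ be as in theorem \ref{thm:contact}, and let $Z=g(P)$. Then $\cK_q \subset T_qZ$ for every $q \in Z_{\rm reg}$.
\end{cor}
\begin{proof}
Let $d=\dim(Z)$, and take $\mu\colon \hat Z \rightarrow Z$ and $\cT$ as in lemma \ref{lem:nash}. Since $g$ is transverse, property (b) of that lemma shows that $\theta$ is non-zero on every fiber of $\cT$. In particular $d \geq 1$. By proposition \ref{prop:vanishing}, the integral of $\mu^*\alpha^d$ is zero. By lemma \ref{lem:alpha} this form is non-negative, so it vanishes identically. It follows that $\alpha^d$ vanishes on a dense open subset of $Z_{\rm reg}$, and thus on all of $Z_{\rm reg}$.

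Hence, for each $q \in Z_{\rm reg}$, the Hermitian form associated to $\alpha$ has a non-zero isotropic vector in $T_qZ$. An isotropic vector of a semipositive form belongs to its kernel. This kernel is the complex line $\cK_q$, so $\cK_q \subset T_qZ$.
\end{proof}

Our next task is to describe the complex submanifolds tangent to $\cK$. This is a local problem.

\begin{prop}\label{prop:rigidity}
Let $S \subset \cP_{\B^n}$ be a locally closed complex submanifold with $\cK_{|S} \subset T_S$. Then every point of $S$ has a neighborhood in $S$ which is open in $\cP_{\B_0}$, for some totally geodesic ball $\B_0 \subset \B^n$ of positive dimension.
\end{prop}
\begin{proof}
We shrink $S$ so that it is connected and carries the frame (\ref{eq:frame}), and we restrict all forms and bundles to $S$. In this proof $T_S$ is the real tangent bundle and $I$ is its complex structure. We will show that $a$ and $b$ take values in a parallel complex subbundle of $E$.

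Put $\rho=(\rho_0-\rho_1)/2$, write $\tau=\tau_1+i\tau_2$ with $\tau_1,\tau_2$ real, and consider the following connection on $E$ and $E$-valued $1$-forms:
\[\nabla=\nabla^0-\frac{i}{2}(\rho_0+\rho_1),\qquad u=\frac{a+b}{2},\qquad v=\frac{a-b}{2i}.\]
The equations (\ref{eq:structure}) become $\nabla a=i\rho\wedge a+\tau\wedge b$ and $\nabla b=\bar\tau\wedge a-i\rho\wedge b$, that is,
\begin{equation}\label{eq:real}
\nabla u=\tau_1\wedge u+(\tau_2-\rho)\wedge v,\qquad \nabla v=(\tau_2+\rho)\wedge u-\tau_1\wedge v.
\end{equation}
Observe that the coefficients in (\ref{eq:real}) are real. Let $\omega=(u,v)\colon T_S \rightarrow E\oplus E$. The kernel of $\omega$ is $\cK$, so its image $W$ is a real subbundle of $E\oplus E$. Consider the endomorphisms
\[J(e,e')=(-e',e),\qquad \sigma(e,e')=(e,-e')\]
of $E \oplus E$. They anticommute with each other and commute with $\nabla$. Since $a$ has type $(1,0)$ and $b$ has type $(0,1)$, we have $\omega\circ I=J\circ\omega$. Thus $J$ preserves $W$.

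We claim that $\sigma$ also preserves $W$. Let $\kappa$ be the section of $\cK$ with $\tau(\kappa)=1$. By hypothesis it is a vector field on $S$. Let $\xi$ be another vector field on $S$. Evaluating (\ref{eq:real}) on $(\kappa,\xi)$ and using $\omega(\kappa)=0$, we get
\[\nabla_\kappa(\omega(\xi))-\omega([\kappa,\xi])=(\sigma+\rho(\kappa)J)\,\omega(\xi).\]
So the operator $\nabla_\kappa-\sigma-\rho(\kappa)J$ maps sections of $W$ to sections of $W$. The same is then true of its commutator with $J$, which is $-2\sigma J$. This proves the claim. As $W$ is invariant by both $\sigma$ and $J$, there is a real subbundle $E_0 \subset E$ such that
\[W=E_0\oplus E_0.\]

Next we show that $E_0$ is parallel for $\nabla$. For $\xi \in T_S$ and a section $e$ of $E_0$, let $\Phi(\xi,e)$ be the class of $\nabla_\xi e$ in $E/E_0$. This is a tensor. The right hand sides in (\ref{eq:real}) take values in $E_0$, so for all $\xi,\eta \in T_S$,
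\[\Phi(\xi,u(\eta))=\Phi(\eta,u(\xi)),\qquad \Phi(\xi,v(\eta))=\Phi(\eta,v(\xi)).\]
Both $u$ and $v$ map $T_S$ onto $E_0$. Hence $\Phi(\xi,\,\cdot\,)=0$ whenever $u(\xi)=0$ or $v(\xi)=0$. But $T_S=\ker u+\ker v$, because $W=E_0\oplus E_0$. We conclude that $\Phi=0$.

It follows that the curvature $R$ of $\nabla$ preserves $E_0$. By lemma \ref{lem:alpha} and (\ref{eq:curvature}),
\[Re=\langle e,a\rangle\wedge a-\langle e,b\rangle\wedge b+\frac{i}{2}\,\alpha\, e.\]
Let $e \in E_0$ be a unit vector, and choose $\xi \in T_S$ with $\omega(\xi)=(e,0)$. Then $a(\xi)=b(\xi)=e$, $a(I\xi)=ie$ and $b(I\xi)=-ie$. On the pair $(\xi,I\xi)$, the forms $\langle e,a\rangle\wedge a$, $\langle e,b\rangle\wedge b$ and $\alpha$ take the values $2ie$, $-2ie$ and $4$ respectively. Therefore
\[R(\xi,I\xi)\,e=6ie.\]
So $ie \in E_0$, and $E_0$ is a complex subbundle. In particular it is also parallel for $\nabla^0$.

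Finally, $a=u+iv$ and $b=u-iv$ now take values in $E_0$. By (\ref{eq:frame}), the derivative of a section of $\C e_0\oplus\C e_1\oplus E_0$ stays in this subbundle, which is thus a constant subspace $V_0 \subset V$. It has signature $(m,1)$, where $m-1$ is the complex rank of $E_0$. Let $\B_0$ be the corresponding ball. Since $e_0,e_1 \in V_0$, remark \ref{rmk:geodesic} gives $S \subset \cP_{\B_0}$. The real dimension of $S$ is $2+{\rm rank}_{\mathbb{R}}(W)=2+4(m-1)$, which is the real dimension of $\cP_{\B_0}$. Hence $S$ is open in $\cP_{\B_0}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:contact}]
Write $X=\B^n/\Gamma$, let $Z=g(P)$, and let $\tilde Z \subset \cP_{\B^n}$ be the preimage of $Z$. It is an analytic set of pure dimension. By corollary \ref{cor:tangent} and proposition \ref{prop:rigidity}, some non-empty open subset of $\tilde Z_{\rm reg}$ is open in $\cP_{\B_0}$, for a totally geodesic ball $\B_0$. Since $\cP_{\B_0}$ is a closed connected complex submanifold, it is an irreducible component of $\tilde Z$.

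The normalization of $\tilde Z$ is a Galois covering, with group $\Gamma$, of the normalization of $Z$, and the latter is compact and connected. One of the connected components of this covering is $\cP_{\B_0}$. Its stabilizer is the stabilizer $\Gamma_0 \subset \Gamma$ of $\B_0$, so the normalization of $Z$ is $\cP_{\B_0}/\Gamma_0$. Thus $Y=\B_0/\Gamma_0$ is a compact ball quotient, the map $Y \rightarrow X$ is a totally geodesic immersion, and $Z$ is the image of $\cP_Y$.
\end{proof}

\begin{rmk}\label{rmk:onto}
In theorem \ref{thm:contact}, the images of $P$ and of $Y$ in $X$ coincide. If this common image has dimension $m$, then $g(P)$ has dimension $2m-1$. In particular, if $g\colon P \rightarrow \cP_X$ is any holomorphic map from a compact connected manifold such that $P \rightarrow X$ is a submersion, then $g$ is transverse by remark \ref{rmk:transverse}, and so it is surjective.
\end{rmk}

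\begin{proof}[Proof of corollary \ref{cor:cones}]
If $M=\cP_X$, we apply remark \ref{rmk:onto} to the inclusion of $Z$. Suppose now that $M$ is the bundle of lines and that $Z \neq M$. The fibers $Z_x$ are then submanifolds of $\PP(T_xX)$ of some dimension $r \leq n-2$. For $\ell \in Z_x$, let $F_\ell \subset T_xX$ be the tangent space along $\ell$ of the affine cone over $Z_x$. These spaces form a holomorphic vector bundle of rank $r+1$ on $Z$. Let
\[P=\{(\ell,h) \in Z\times_X\cP_X \mid F_\ell \subset h\}.\]
This is a $\PP^{n-r-2}$-bundle over $Z$. So $P$ is a compact connected manifold of dimension $2n-2$, and $P \rightarrow X$ is a submersion. By remark \ref{rmk:onto}, $P$ maps onto $\cP_X$. This is absurd, since $\cP_X$ has dimension $2n-1$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:split}]
Let $m=\dim(Y)$, and let $c \geq 1$ be the corank of $\cD$. Let $P \rightarrow Y$ be the $\PP^{c-1}$-bundle of hyperplanes of $f^*T_X$ containing $\cD$. None of these hyperplanes contains $T_Y$, so the natural map $P \rightarrow \cP_X$ is transverse, by remark \ref{rmk:transverse}. By theorem \ref{thm:contact}, $f(Y)$ is the image of a totally geodesic immersion of a compact manifold, necessarily of dimension $m$. Locally this image is a finite union of totally geodesic submanifolds of dimension $m$, and each germ of $f$ takes values in one of them. Hence $f$ is totally geodesic.

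By remark \ref{rmk:onto} we also have $m+c-1=\dim(P) \geq 2m-1$. So $c \geq m$, and the surjection $T_Y \rightarrow f^*T_X/\cD$ is an isomorphism.
\end{proof}

\begin{rmk}
In theorem \ref{thm:main}, compactness cannot be weakened to finiteness of the volume. Let $\lambda=e^{i\pi/3}$ and $F=\C/\mathbb{Z}[\lambda]$. Blow up the origin of $F\times F$, and remove the strict transforms of the two axes, of the diagonal and of the graph of $\lambda$. The result is a ball quotient of finite volume (\cite{hirzebruch}, \cite{holzapfel}). On the blow-up, the first projection has a single critical point, and this point lies on the strict transform of $\{0\}\times F$. So the projection restricts to a submersion on the ball quotient.
\end{rmk}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $\cD \subsetneq T_X$ be a holomorphic subbundle, and let $P \subset \cP_X$ be the set of hyperplanes containing $\cD$. Then $P$ is a projective bundle over the compact manifold $X$, so $P=\cP_X$ by remark \ref{rmk:onto}. Thus each fiber $\cD_x$ lies in every hyperplane of $T_xX$, which means that $\cD=0$.
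\end{proof}

\begin{thebibliography}{Dem02}

\bibitem[Bot70]{bott}
R.~Bott.
\newblock On a topological obstruction to integrability.
\newblock In {\em Global Analysis}, Proc. Sympos. Pure Math. 16, pages 127--131. Amer. Math. Soc., 1970.

\bibitem[Bru97]{brunella}
M.~Brunella.
\newblock Feuilletages holomorphes sur les surfaces complexes compactes.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 30:569--594, 1997.

\bibitem[CM90]{caomok}
H.-D. Cao and N.~Mok.
\newblock Holomorphic immersions between compact hyperbolic space forms.
\newblock {\em Invent. Math.}, 100:49--61, 1990.

\bibitem[Dem02]{demailly}
J.-P. Demailly.
\newblock On the Frobenius integrability of certain holomorphic $p$-forms.
\newblock In {\em Complex Geometry (G\"ottingen, 2000)}, pages 93--98. Springer, 2002.

\bibitem[Eas08]{eastwood}
M.~Eastwood.
\newblock Notes on projective differential geometry.
\newblock In {\em Symmetries and Overdetermined Systems of Partial Differential Equations}, IMA Vol. Math. Appl. 144, pages 41--60. Springer, 2008.

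\bibitem[Gra69]{gray}
A.~Gray.
\newblock A note on manifolds whose holonomy group is a subgroup of ${\rm Sp}(n)\cdot{\rm Sp}(1)$.
\newblock {\em Michigan Math. J.}, 16:125--128, 1969.

\bibitem[Hir84]{hirzebruch}
F.~Hirzebruch.
\newblock Chern numbers of algebraic surfaces: an example.
\newblock {\em Math. Ann.}, 266:351--356, 1984.

\bibitem[Hol86]{holzapfel}
R.-P. Holzapfel.
\newblock Chern numbers of algebraic surfaces: Hirzebruch's examples are Picard modular surfaces.
\newblock {\em Math. Nachr.}, 126:255--273, 1986.

\bibitem[Jah05]{jahnke}
P.~Jahnke.
\newblock Submanifolds with splitting tangent sequence.
\newblock {\em Math. Z.}, 251:491--507, 2005.

\bibitem[Kap98]{kapovich}
M.~Kapovich.
\newblock On normal subgroups in the fundamental groups of complex surfaces.
\newblock Preprint, 1998.

\bibitem[KM10]{koziarzmok}
V.~Koziarz and N.~Mok.
\newblock Nonexistence of holomorphic submersions between complex unit balls equivariant with respect to a lattice and generalizations.
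\newblock {\em Amer. J. Math.}, 132:1347--1363, 2010.

\bibitem[Liu96]{liu}
K.~Liu.
\newblock Geometric height inequalities.
\newblock {\em Math. Res. Lett.}, 3:693--702, 1996.

\bibitem[Mok05]{mok}
N.~Mok.
\newblock On holomorphic immersions into K\"ahler manifolds of constant holomorphic sectional curvature.
\newblock {\em Sci. China Ser. A}, 48(suppl.):123--145, 2005.

\bibitem[Nob75]{nobile}
A.~Nobile.
\newblock Some properties of the Nash blowing-up.
\newblock {\em Pacific J. Math.}, 60:297--305, 1975.

\end{thebibliography}
\end{document}
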